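\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]

\newcommand{\m}[1]{\mathsf{#1}}
\newcommand{\cons}{\mathbin{::}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Der}{\mathcal{D}}
\newcommand{\For}{\mathcal{F}}
\newcommand{\Gau}{\mathcal{G}}

\title{Annotated Potentials and\\ the Forward Variant of Pairing Heaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the amortised complexity of the forward variant of pairing heaps, which
Fredman, Sedgewick, Sleator and Tarjan left open in 1986. On heaps with at most $n$ nodes,
insertion and meld take $O(1)$, decrease-key takes $O(\log\log n)$ and deletion of the
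minimum takes $O(\log n)$ amortised time. This matches the known lower bounds. The best
earlier bound, for insertion and deletion only, was $O(\log n\cdot 4^{\sqrt{\log n}})$.
In the proof, as in type-based resource analysis, the potential of a subtree
is governed by an annotation received from its context.
\end{abstract}

\section{Introduction}

Pairing heaps, due to Fredman, Sedgewick, Sleator and Tarjan~\cite{FSST}, have long served
as a test case for amortised analysis~\cite{Tarjan}. Their variants differ in how the
children of a deleted root are linked together again. For the standard variant,
\cite{FSST} bounds every operation by $O(\log n)$. Iacono~\cite{Iacono} reduced the cost of
insertion to $O(1)$, and Pettie~\cite{Pettie} proved a bound of $O(4^{\sqrt{\log\log n}})$ for
decrease-key. Sinnamon and Tarjan~\cite{ST} obtained $O(\log n)$ for deletion and
$O(\log\log n\cdot\log\log\log n)$ for decrease-key in the multipass variant. Tarjan and
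Xu~\cite{TX} recently did the same for a simplified variant. In the other direction,
Fredman~\cite{Fredman} showed that decrease-key needs $\Omega(\log\log n)$ amortised time if
insertion and deletion take $O(\log n)$.

The lower bound applies to the \emph{forward} (or front-to-back) variant of~\cite{FSST},
but none of these upper bounds does. For this variant \cite{FSST} gives only $O(\sqrt n)$.
Dorfman, Kaplan, Kozma and Zwick~\cite{DKKZ} improved this to
$O(\log n\cdot4^{\sqrt{\log n}})$ for sequences of insertions and deletions. They asked for
the exact complexity, and whether decrease-key can take $o(\log n)$ time. To our knowledge
no polylogarithmic bound has been known, even when the heap is only used for sorting.
We recall the data structure in the form of a rewrite system.

\begin{example}\label{ex:heap}
A non-empty heap is a tree $\m{node}(k,xs)$ with least key $k$ and list of children $xs$.
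The constant-time operation $\m{link}$ compares the roots of two trees. The root with the
larger key, the \emph{loser}, becomes the leftmost child of the other root, the
\emph{winner}. Meld links two heaps, and insertion is a meld with a one-node heap.
Decrease-key on a node other than the root cuts the node, with its subtree, from its parent
and links it with the root. Deletion of the minimum is given by the following rules.
\begin{alignat*}{4}
1\colon&&\ \m{del}(\m{node}(k,\m{nil}))&\to\m{empty}
&\qquad 5\colon&&\ \m{pair}(x\cons\m{nil})&\to x\cons\m{nil}\\
2\colon&&\ \m{del}(\m{node}(k,x\cons xs))&\to\m{acc}(\m{pair}(x\cons xs))
&\qquad 6\colon&&\ \m{pair}(\m{nil})&\to\m{nil}\\
3\colon&&\ \m{pair}(x\cons y\cons xs)&\to\m{link}(x,y)\cons\m{pair}(xs)
&\qquad 7\colon&&\ \m{acc}(x\cons\m{nil})&\to x\\
4\colon&&\ \m{acc}(x\cons y\cons xs)&\to\m{acc}(\m{link}(x,y)\cons xs)
\end{alignat*}
We call the arguments of $\m{pair}$ and $\m{acc}$ the \emph{root list}, and their
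evaluations the \emph{pairing round} and the \emph{accumulation round}. Both rounds run
from left to right.
\end{example}

The usual potentials measure a tree by the logarithm of the ratio between the total size
of its right siblings and its own size. Apply $\m{acc}$ to trees of sizes
$2^t,\dots,4,2$, of which the first has the least key. Initially every ratio is bounded.
Rule~4 reverses the order of the losers, after which the tree of size $2^i$ has ratio about
$2^{t-i}$. So $t-1$ links raise the sum of the logarithms by $\Theta(t^2)$. Yet the losers
still have the same neighbours, and it is neighbours that the next pairing round will link.
A potential read off the shape of the tree in this way forgets that the list is harmless.

Hofmann and Moser~\cite{HM} met a similar obstacle in relating amortised analysis to
polynomial interpretations. Building on~\cite{HJ}, they interpret a term relative to an
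\emph{annotation} supplied by its context, give a potential to partially evaluated terms
too, and check the rules one at a time. Our analysis has a similar form, and we adopt their term.
We obtain the following results. We define an abstract rewrite system on lists of valued
items, and a potential for annotated lists that is insensitive to reversal. With its help
we show that increasing a value by $J$ can cause only $O(\log(1+J))$ links in the amortised
sense (see Theorem~\ref{t:sound}). By annotating the heap itself, we then prove that $I$
insertions, $K$ decrease-keys and $D$ deletions, with any melds in between, perform
\[
  O(I+K\log\log n+D\log n)
\]
links (see Theorem~\ref{t:main}). This answers both questions of~\cite{DKKZ}. The argument
rests on three observations.
\begin{itemize}
\item A child can be annotated with a \emph{label} that records the state of its parent at
  the time of the link. It may keep this label when accumulation gives it a new parent.
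\item Neighbouring labels usually agree. The disagreements, measured by a concave function,
  are paid for by a potential on the sequence of labels.
\item What the label does not account for, the \emph{residual}, evolves by the rules of the
  abstract system, on an exponentially smaller scale. So annotation can be iterated.
\end{itemize}

Several ingredients have precursors. Comparing a child with its parent as it was at the time
of the link is the idea behind the link ranks of~\cite{ST}. The classification of nodes and
links by their future comes from~\cite{Iacono,ST}, and slowly growing functions of size
ratios appear in~\cite{Pettie}. Links that subtract one value from another are the basis
of~\cite{DKKZ}. The boxes of~\cite{DKKZ} and the groups of~\cite{TX} are, like our runs,
blocks of siblings that are followed through several deletions. What we add is the
multi-scale potential of Section~\ref{s:annot} and the iteration of annotations.

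Section~\ref{s:forests} introduces the abstract system. Section~\ref{s:annot} defines
annotations and their potential, and Section~\ref{s:sound} proves the bound for the
abstract system. The main result follows in Section~\ref{s:heaps}, and
Section~\ref{s:concl} lists some remaining questions.

\section{Valued Forests}\label{s:forests}

Logarithms are binary, and $a^+=\max(a,0)$. The reversal of a list $B$ is written
$\overline B$. For $d\geqslant1$ and $J\geqslant0$ we put
\[
 \varphi_0(d)=d-1,\qquad \varphi_1(d)=d^{1/4}-1,\qquad \varphi_2(d)=\log d,\qquad
 T_i(J)=\varphi_i(1+J).
\]
The functions $T_i$ are called \emph{tariffs}. They are increasing and concave and vanish
at $0$, hence they are subadditive. Moreover $T_1(J)\leqslant\min(J,J^{1/4})$ and
$T_2\leqslant6T_1$.

\begin{definition}
A \emph{forest} consists of finitely many \emph{items} and \emph{heads}, together called
\emph{cells}, arranged in disjoint lists. Each head belongs to an item $x$, is written
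$\hat x$, and is the first cell of its list. A list without a head is \emph{free}. In a
\emph{valued forest} each item $x$ has a \emph{value} $d(x)\in[1,\infty]$, and exactly the
items of finite value have heads. We speak of \emph{finite} and \emph{infinite} items.
\end{definition}

One should think of the items behind $\hat x$ as the children of $x$.

\begin{definition}\label{d:steps}
Valued forests are rewritten by the following steps. Each step has a \emph{charge} with
respect to a tariff $T$.
\begin{enumerate}
\item \emph{Create} an item of value $1$ or $\infty$. The item, and its head if it has one,
  form new singleton lists. The charge is $1$.
\item \emph{Erase} an infinite item, \emph{reverse} a free list, or \emph{append} a free
  list to another list. The charge is $0$.
\item \emph{Cut} a list in two, directly before or behind an item of value $1$, or directly
  behind the head of such an item. The charge is $1$.
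\item \emph{Lower} a finite value, at charge $0$, or \emph{raise} it by a finite amount $J$,
  at charge $T(J)$.
\item \emph{Pair} a free list $x_1\dots x_k$ with $k\geqslant2$. Each pair
  $x_{2j-1},x_{2j}$ forms a \emph{link} with a winner $v$ and a loser $w$, chosen so that
  $d(v)\leqslant d(w)$. The winner stays in place. If $v$ is infinite, $w$ is erased.
  Otherwise $w$ moves directly behind $\hat v$ and gets the value $\max(1,d(w)-d(v))$.
  The link is \emph{degenerate} if $d(v)=\infty$ or if $d(w)<2$ before the step. The charge
  is $1$ plus the number of degenerate links.
\item \emph{Fold} a free list $p_1B_1\dots p_rB_r$, where $p_j$ is an item of finite value
  $d_j$ and $B_j$ is a possibly empty block of items of value at least $d_j$. The sequence
  $\overline{B_j}\,p_{j-1}$ (for $j=1$, just $\overline{B_1}$) moves directly behind
  $\hat p_j$. For $j<r$ the item $p_j$ gets the value $1+(d_j-d_{j+1})^+$. The item $p_r$
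  remains alone in the free list and gets the value $1$. The charge is
  \[
    1+\log d_1+\sum_{j<r}(\log d_{j+1}-\log d_j)^+ +\#\{j<r\mid d_j<4\}.
  \]
\end{enumerate}
A \emph{derivation} is a finite sequence of steps starting from the empty forest. Its
\emph{cost} is the number of links in its pair steps, and its charge is the sum of the
charges of its steps. The tariff $T$ is \emph{sound} for a class of derivations if, for
some constant $A\geqslant1$, the cost of each of them is at most $A$ times its charge.
\end{definition}

Only a raise step can increase a value. Once an item has been lowered to $1$, it can be
taken out of its list, or the list can be rearranged at this point, by $O(1)$ cuts and
appends. The linear tariff is easy to handle.

\begin{lemma}\label{l:base}
$T_0$ is sound for derivations without folds.
\end{lemma}
\begin{proof}
Let $R$ be the number of maximal intervals, in all lists, that consist of heads and infinite
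items. Put $\Psi=2R+3\sum(d(x)-1)$, where the sum ranges over the finite items. A step of
one of the first four kinds increases $\Psi$ by at most three times its charge.

Consider a pair step with $f$ links between finite items, $f_0$ of them degenerate, $m$ links
between a finite and an infinite item, and $u$ links between infinite items. Suppose the
free list contains $R_0$ of the intervals beforehand. Then $m\leqslant2R_0$, and afterwards
the list contains at most $u+1$ infinite items. Placing a loser behind a head leaves $R$
unchanged if the loser is infinite, and adds at most $1$ otherwise. A non-degenerate link
between finite items reduces the value of the loser by at least $1$. Hence
\[
 (f+m+u)+\Delta\Psi\leqslant f+2R_0+u+2(f+u+1-R_0)-3(f-f_0)=2+3u+3f_0 ,
\]
which is again at most three times the charge. As $\Psi$ starts at $0$ and is never
negative, the lemma holds with $A=3$.
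\end{proof}

\section{Annotated Forests}\label{s:annot}

An annotation divides the logarithm of a value into two shares, in the manner of the sharing
relation of~\cite{HM}.

\begin{definition}\label{d:annot}
A forest is \emph{labelled} if every cell $z$ has a \emph{label} $\lambda(z)\in[0,\infty)$.
The \emph{category} of an item $x$ of a valued forest is $c(x)=\log d(x)$. A labelling is an
\emph{annotation} if
\[
  \lambda(x)\leqslant c(x)\ \text{ for all items $x$}\qquad\text{and}\qquad
  \lambda(\hat x)=c(x)+1\ \text{ for all heads $\hat x$}.
\]
The \emph{residual} of $x$ is $e(x)=1+c(x)-\lambda(x)\in[1,\infty]$. Replacing all values by
residuals yields the \emph{residual forest}.
\end{definition}

\begin{example}
Let $v$ and $w$ have values $8$ and $1024$, and let both have label $2$. Their residuals are
$2$ and $9$. A link changes the value of $w$ to $1016$, so its category hardly moves. But if
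$w$ takes over the label $4$ of $\hat v$, its residual falls below $7=9-2$. Thus a link
between items of equal label is also a link in the residual forest.
\end{example}

We need a potential that pays for links between items of different labels. It is defined for
arbitrary labelled forests.

\begin{definition}\label{d:potential}
A \emph{band} $b$ is an interval $[\theta,\theta+h)$, with $\theta>0$ and
$0<h\leqslant\infty$, together with a \emph{capacity} $L(b)\geqslant1$. The \emph{status} of
a label, or of a cell with this label, is \emph{below}, \emph{inside} or \emph{above} $b$.
A \emph{run} of $b$ is a maximal interval of a list in which no cell is below $b$. The
\emph{weight} of a run is $L(b)$ if the run contains a head that is inside $b$. Otherwise it
is the minimum of $L(b)$ and the number of its items inside $b$. Let $\Phi_b$ be the total
weight of all runs. A \emph{gauge} is a measure $\mu$ on a family of bands, and the
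\emph{potential} of the forest is $\Phi=\int\Phi_b\,d\mu(b)$.
\end{definition}

\begin{lemma}\label{l:gauge}
Let $0<\eps<1$ and $i\in\{0,1\}$. There is a gauge $\Gau_i$ such that the following hold for
all $0\leqslant a\leqslant a'$.
\begin{enumerate}
\item[(G1)] The bands with $a$ below and $a'$ inside have measure at least $T_i(a'-a)$.
\item[(G2)] The integral of $1/L$ over the bands with $a$ inside is at most $\eps$.
\item[(G3)] The integral of $L$ over the bands in which $a$ and $a'$ differ in status is
  $O(\varphi_{i+1}(2^{a'})-\varphi_{i+1}(2^a))$, with a constant depending only on $\eps$.
  For $i=1$ this is $O(a'-a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\Gau_0$ take the bands $[\theta,\infty)$ with measure $d\theta$ and capacity
$6\cdot2^{\theta/4}/\eps$. The measure in (G1) is $a'-a$. Property (G2) holds as
$\int_0^\infty2^{-\theta/4}d\theta<6$, and the integral in (G3) is
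$O(2^{a'/4}-2^{a/4})$.

For $\Gau_1$ take, for every integer $q\geqslant0$, the bands $[\theta,\theta+16^q)$ with
measure $2\cdot8^{-q}d\theta$ and capacity $4^{q+1}/\eps$. With $J=a'-a$, the measure in (G1)
is $\sum_q2\cdot8^{-q}\min(J,16^q)$. If $J\leqslant1$, its first term is $2J$. If
$16^q\leqslant J<16^{q+1}$, the term of index $q$ is $2^{q+1}>J^{1/4}$. This proves (G1).
The integral in (G2) is at most $\sum_q2\cdot8^{-q}\,16^q\,\eps/4^{q+1}=\eps$. Finally, the
status differs only if $\theta$ or $\theta+16^q$ lies in $(a,a']$. So the integral in (G3)
is at most $\sum_q2\cdot8^{-q}\cdot2J\cdot4^{q+1}/\eps=32J/\eps$.
\end{proof}

For the rest of this section $\Phi$ refers to one of the gauges $\Gau_i$. The label $0$ is
below every band, so (G3) with $a=0$ shows that $\Phi$ is finite.

\begin{lemma}\label{l:elem}
\begin{enumerate}
\item[(a)] $\Phi$ does not increase when we erase an item, reverse or append a free list,
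  cut next to a cell of label $0$, add a singleton list of label $0$, or insert a new item
  directly behind a head and give it the label of this head.
\item[(b)] Changing the label of one cell from $a$ to $a'$, or from $a'$ to $a$, increases
  $\Phi$ by at most the integral in (G3).
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a band $b$. The weight of a run does not increase when a cell is removed from it, and the
union of two runs weighs at most as much as both together. A cut next to a cell below $b$
splits no run. This proves (a) except for the insertion. If the head is below $b$, the
insertion changes no run. Otherwise the new item joins the run of the head. Either the head
is inside $b$ and the weight is $L(b)$ already, or both cells are above $b$ and the weight
is unchanged.

For (b), nothing happens unless the status of the cell changes. In that case its run is
split into at most two parts, or it forms a run together with at most two old ones, or one
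run changes its weight. Each of these adds at most $L(b)$.
\end{proof}

The next lemma is the reason why reversal does no harm.

\begin{lemma}\label{l:transfer}
Suppose that a free list ends in an item $p$ followed by a block $B$, and that $z$ is a head
with label $\beta\geqslant\lambda(p)$. Move $\overline B$ directly behind $z$, and replace
the label of each $w\in B$ by $\max(\lambda(w),\beta)$. Then $\Phi$ does not increase.
\end{lemma}
\begin{proof}
Fix a band $b=[\theta,\theta+h)$. Suppose $\theta\leqslant\beta$. Removing $B$ does not
increase $\Phi_b$, and all inserted items join the run of $z$. If $z$ is inside $b$, this run
has weight $L(b)$ already. If $z$ is above $b$, then so are all inserted items.

Suppose $\theta>\beta$. Then no item of $B$ changes its status, and $p$ and $z$ are below $b$.
So every run that meets $B$ lies within $B$ and is moved as a whole, and no run is split by
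the insertion. At most two runs merge, which does not increase $\Phi_b$.
\end{proof}

Pairing releases enough potential to pay for the differences between neighbouring labels,
up to a small fraction of the length of the list.

\begin{lemma}\label{l:pair}
Let $x_1\dots x_k$ be a free list. Erase from each pair $x_{2j-1},x_{2j}$ an item whose label
is the larger of the two, and let $\Delta$ be the resulting decrease of $\Phi$. Then
\[
  \sum_{1\leqslant j<2\lfloor k/2\rfloor}T_i\bigl(|\lambda(x_{j+1})-\lambda(x_j)|\bigr)
  \leqslant3\Delta+12\eps k .
\]
\end{lemma}
\begin{proof}
Call an erased item \emph{exposed} for a band $b$ if it is inside $b$ and, before the
erasure, some item within distance two of it is below $b$. Let $X_b$ be the number of
exposed items.

Consider a term of the sum. Name its two items $u$ and $y$ so that
$\lambda(u)\geqslant\lambda(y)$, and let $z$ be the erased item of the pair containing $u$.
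Then $\lambda(z)\geqslant\lambda(u)$, and $y$ is within distance two of $z$. By (G1) the term
is at most the measure of the set of bands for which $z$ is exposed. Each $z$ serves at most
three terms, so the sum is at most $3\int X_b\,d\mu$.

Now fix $b$, and let $k_b$ be the number of items of the list inside $b$. A run with at most
$L(b)$ items inside loses one unit of weight for each of its exposed items. There are at most
$k_b/L(b)$ other runs in the list. Each of them has at most four exposed items, since an
exposed item is among the first two or the last two of its run. Merging runs does not add
weight, so $\Phi_b$ decreases by at least $X_b-4k_b/L(b)$. Integration and (G2) yield
$\int X_b\,d\mu\leqslant\Delta+4\eps k$.
\end{proof}

\section{Soundness of the Logarithmic Tariff}\label{s:sound}

We improve Lemma~\ref{l:base} in two stages. At each stage we annotate a derivation and
apply the previous bound to its residual forests.

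\begin{theorem}\label{t:sound}
$T_1$ is sound for derivations without folds, and $T_2$ is sound for all derivations.
\end{theorem}
\begin{proof}
Let $i\in\{0,1\}$, and assume that $T_i$ is sound with constant $A$ for derivations without
folds. For $i=0$ this is Lemma~\ref{l:base}, and for $i=1$ it is the outcome of the case
$i=0$. Put $\varphi=\varphi_{i+1}$ and $\eps=1/(72A)$, and use the gauge $\Gau_i$. Let $\Der$
be a derivation with cost $N$ and $T_{i+1}$-charge $C$, without folds if $i=0$. We show
$N=O(C)$.

Let $V$ be the sum of $|\varphi(d)-\varphi(d')|$ over all changes of a finite value from $d$
to $d'$ in $\Der$. For each item, $\varphi(d(x))$ starts at $0$ and stays non-negative. By
concavity a raise by $J$ increases it by at most $T_{i+1}(J)$. Hence $V\leqslant2C$. We call
an amount arising at a step \emph{covered} if it is at most a constant times the sum of the
charge of the step and its contribution to $V$. Covered amounts add up to $O(C)$.

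We annotate the forests of $\Der$ one after the other. At the same time we build a derivation
$\Der'$ without folds that passes through their residual forests and has cost $N$. All
increases of $\Phi$ will be covered. So will all $T_i$-charges of $\Der'$, except for one
term in case~4. By Lemma~\ref{l:elem}(b) and (G3), when a value changes from $d$ to $d'$,
the following are covered: moving a label within the interval between $\log d$ and
$\log d'$, updating the label of the head, and the amount $|\log d-\log d'|$ itself.

\begin{enumerate}
\item Suppose the step creates, erases, reverses or appends. A new item gets label $0$.
  A new head is added with label $0$ and relabelled to $1$, which increases $\Phi$ by $O(1)$.
  Otherwise Lemma~\ref{l:elem}(a) applies. $\Der'$ performs the same step.

\item Suppose the step is a cut. An item of value $1$ has label $0$ and residual $1$, so
  $\Der'$ can perform the same cut. A cut next to the item does not increase $\Phi$. For a cut
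  behind its head, we change the label of the head from $1$ to $0$, cut, and change it back.
  This adds $O(1)$.

\item Suppose the category of $x$ is lowered or raised from $c$ to $c'$. We replace
  $\lambda(x)$ by $\min(\lambda(x),c')$ and update the head. If $c'\leqslant c$, the residual
  does not increase, and $\Der'$ lowers it. Otherwise $\Der'$ raises it by $c'-c$, at the
  covered charge $T_i(c'-c)\leqslant c'-c$.

\item Suppose the step pairs a list. Consider a link with winner $v$ and loser $w$, and let
  $\kappa=\min(\lambda(v),\lambda(w))$. First $\Der'$ raises the residuals to $1+c(v)-\kappa$
  and $1+c(w)-\kappa$. This is charged at most
  \begin{equation}\label{eq:exc}
    T_i\bigl(|\lambda(v)-\lambda(w)|\bigr),
  \end{equation}
  the exceptional term. Now $\Der'$ can pair the list with the same winners. For finite $v$
  this gives $w$ the value $\max(1,c(w)-c(v))$.

  In the annotated forest we erase items as in Lemma~\ref{l:pair}. The remaining item of each
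  pair has label $\kappa$ and from now on stands for $v$. If $v$ is finite, we insert $w$ behind
  $\hat v$ with label $c(v)+1$, which does not increase $\Phi$. If $w$ is infinite we are done.
  Otherwise let $d$ and $d'$ be its old and new value. We lower its label to
  $\min(c(v)+1,\log d')$ and update its head. Its residual is then
  $\max(1,\log d'-c(v))$, and $\Der'$ lowers its value accordingly.

  It remains to cover this lowering of the label, and the charge for links that are
  degenerate in $\Der'$. Links between infinite items are degenerate in $\Der$ as well. Call a
  link between finite items \emph{close} if $d<3d(v)$. If the label is lowered, then
  $d-d(v)\leqslant d'<2d(v)$, so the link is close. If $1+c(w)-\kappa<2$, then
  $c(w)<c(v)+1$, and again the link is close. For a close link the two amounts together are
  $O(1+\varphi(2d)-\varphi(d'))$, because $c(v)+1\leqslant\log2d$. If $d<2$, this is $O(1)$
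  and the link is degenerate in $\Der$. If $d\geqslant2$, then $d'\leqslant2d/3$, and for both
  choices of $\varphi$
  \[
    1+\varphi(2d)-\varphi(d)=O\bigl(\varphi(d)-\varphi(2d/3)\bigr).
  \]
  So the amounts are $O(\varphi(d)-\varphi(d'))$. In either case they are covered.

\item Suppose the step folds $p_1B_1\dots p_rB_r$. Then $i=1$, and changing a label by $J$
  adds $O(J)$ to $\Phi$. Let $c_j=\log d_j$, and let $c'_j\leqslant c_j$ be the new category
  of $p_j$. The sum $\sum_j(c_j-c'_j)$ is covered. So is
  \[
    \sum_{j<r}|c_{j+1}-c_j|\leqslant c_1+2\sum_{j<r}(c_{j+1}-c_j)^+ .
  \]
  Each $j<r$ satisfies $d_j<4$, or $c_{j+1}<c_j-1$, or else
  $1+(d_j-d_{j+1})^+\leqslant3d_j/4$ and thus $c_j-c'_j\geqslant\log(4/3)$. Hence $r$ is
  covered too.

  For each $j<r$ we insert a copy of $p_j$ behind $\hat p_{j+1}$ with label $c_{j+1}+1$, and
  lower this label to $\min(c_{j+1}+1,c'_j)$. Next, for $j=r,\dots,1$, we give $\hat p_j$ the
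  label $c_j$, move $B_j$ by Lemma~\ref{l:transfer}, erase the original $p_j$, and give
  $\hat p_j$ the label $c'_j+1$. Finally we add $p_r$ as a singleton with label $0$. The result
  is an annotation, since the items of $B_j$ have category at least $c_j$. The increase of
  $\Phi$ is bounded by a constant times the three covered quantities above.

  $\Der'$ lowers all $p_j$ to $1$ and rearranges the lists by $O(r)$ cuts, reversals and
  appends. The residuals in the blocks have not increased, and $\Der'$ lowers them as needed.
  For $j<r$ it raises $p_j$ to its new residual $\max(1,c'_j-c_{j+1})$, at a charge of at most
  $|c_j-c_{j+1}|$. All of this is covered.
\end{enumerate}

The potential starts at $0$ and is never negative. Therefore its decreases in the applications
of Lemma~\ref{l:pair} add up to at most the sum of its increases, which is $O(C)$. A pair step
on $k\geqslant2$ items has at least $k/3$ links. So by Lemma~\ref{l:pair} the
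terms~\eqref{eq:exc} add up to at most $O(C)+36\eps N$. Applying the assumption to $\Der'$
gives
\[
  N\leqslant A\,(O(C)+36\eps N)=O(C)+N/2 ,
\]
and hence $N=O(C)$.
\end{proof}

\section{The Forward Variant}\label{s:heaps}

We fix a finite sequence of operations on initially empty heaps, with $I$ insertions, $K$
decrease-keys and $D$ deletions, in which no heap has more than $n\geqslant4$ nodes. Nothing
is assumed about which node wins a link. Links made by insertion, meld or decrease-key are
called \emph{outer}. The following classification is adapted from~\cite{Iacono,ST}.

\begin{definition}
A node is \emph{temporary} if it is deleted at some point of the sequence, and
\emph{permanent} otherwise. A link is \emph{real} if the edge it creates lasts until the
winner is deleted, and \emph{phantom} otherwise. The loser of a real link is a \emph{real
child} of the winner while the edge lasts. The \emph{size} $s(x)$ is the number of temporary
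nodes reachable from $x$, including $x$, by descending to real children. The \emph{growth} of
a real link with winner $v$ and loser $w$ is $\log((s(v)+s(w))/s(v))$, with sizes taken before
the link.
\end{definition}

The winner of a real link is temporary. Hence permanent nodes have size $0$, while temporary
nodes have size between $1$ and $n$. When a root is deleted, all its children are real.

\begin{lemma}\label{l:count}
\begin{enumerate}
\item[(a)] There are at most $I+K$ phantom links, and at most $K$ of them involve a temporary
  node.
\item[(b)] There are at most $I+K$ outer links, and at most $D+K$ of them join two temporary
  nodes.
\item[(c)] The growths of all real links add up to at most $D\log n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The edge of a phantom link is cut by a decrease-key or is still present at the end. The latter
is impossible if one of its ends is temporary. This gives (a).

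An outer link reduces the number of trees by one. This number goes up only at an insertion
or a cut, and then by one. The same argument applies to the number of trees that contain a
temporary node. As there are $D$ temporary nodes, (b) follows.

The size of a node changes only when the node wins a real link. So the growths of the links won
by one node add up to at most $\log n$, which gives (c).
\end{proof}

Put $\Gamma=I+K\log\log n+D\log n$. We call an amount \emph{affordable} if it is a sum of
terms of the following kinds:
\begin{itemize}
\item $O(1)$ for an outer or phantom link;
\item $O(\log\log n)$ for a phantom link involving a temporary node, or for an outer link
  between two temporary nodes;
\item $O(\log n)$ for the insertion or the deletion of a temporary node;
\item $O(g)$ for a real link of growth $g$.
\end{itemize}
Each link and each operation will be used a bounded number of times. By Lemma~\ref{l:count}
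the affordable amounts therefore add up to $O(\Gamma)$.

\paragraph{The annotated heap}
We follow the operations with a forest $\For$. For each temporary node $x$ currently in a
heap, $\For$ has a list consisting of $\hat x$ and the real children of $x$ in their order.
During a deletion it also has the root list, as a free list. A node $x$ has the category
$c(x)=\log(n/s(x))$, which is infinite for permanent nodes. We keep $\For$ annotated in the
sense of Definition~\ref{d:annot}, and all labels will lie in $[0,1+\log n]$. The potential is
taken in the gauge $\Gau_1$, with a constant $\eps$ to be fixed later. So changing a label by
$J$ adds $O(J)$ to $\Phi$.

In parallel we build a derivation $\Der$, charged with the tariff $T_2$. Its current forest is
the residual forest of $\For$, together with a singleton of value $1$ for each temporary node
that is not an item of $\For$. What is left of deleted nodes is ignored. Finite residuals are at
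most $1+\log n$. Thus lowering an item to $1$ and raising it to any finite residual is charged
$O(\log\log n)$.

To \emph{attach} the loser $w$ of a real link to the winner $v$, we insert $w$ behind $\hat v$
with label $c(v)+1$, and lower this label to $c(w)$ if it exceeds $c(w)$. Here the categories
are those just before the link. The residual of $w$ becomes
\begin{equation}\label{eq:attach}
  \max(1,c(w)-c(v)).
\end{equation}
We then decrease the label of $\hat v$ by the growth $g$ of the link. The label of $w$ is lowered
only if $s(w)>s(v)/2$. In that case $g\geqslant\log(3/2)$, and the label falls by
$1+\log(s(w)/s(v))\leqslant1+g$. Hence attaching adds $O(g)$ to $\Phi$, which is affordable.

\begin{lemma}\label{l:outer}
Outside the pairing and accumulation rounds, all increases of $\Phi$ and all charges of $\Der$
are affordable.
\end{lemma}
\begin{proof}
When a temporary node is inserted, $\For$ receives a head of label $1+\log n$, and $\Der$
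creates an item. When a root $u$ is deleted, we relabel $\hat u$ to $0$ and cut behind it, and
$\Der$ makes the same cut. Both events add $O(\log n)$ to $\Phi$. The insertion of a permanent
node, a phantom outer link and the cut made by a decrease-key change nothing.

For a real outer link we attach the loser. The winner has value $1$ in $\Der$, so the loser can
be placed behind its head at charge $O(1)$. A permanent loser is first created as an infinite
item. A temporary loser is afterwards raised to~\eqref{eq:attach}, at charge $O(\log\log n)$.
\end{proof}

The \emph{variation} of a labelled list $x_1\dots x_k$ is
$\sum_{j<k}T_2(|\lambda(x_{j+1})-\lambda(x_j)|)$. Since $T_2$ is increasing and subadditive,
erasing items does not increase the variation. For the same reason the variation is at least
$T_2$ of the difference between any two labels in the list.

\begin{lemma}\label{l:pairing}
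Consider a pairing round on a root list of length $k\geqslant2$ and variation $W$. It can be
followed in $\For$ and $\Der$ so that $\Der$ makes $\lfloor k/2\rfloor$ links and the following
hold up to affordable amounts. The potential decreases by some $\Delta\geqslant0$ with
$W\leqslant18\Delta+72\eps k$. The charge of $\Der$ is at most $W$. The new root list has
variation at most $W$.
\end{lemma}
\begin{proof}
In $\For$ we erase items as in Lemma~\ref{l:pair}. As $T_2\leqslant6T_1$, this gives the bound on
$W$. An unpaired last item contributes at most $T_2(1+\log n)$ to $W$, which is affordable.
The remaining item of a pair carries the smaller label $\kappa$ and stands for the winner. If the
link is real, of growth $g$, we attach the loser. We also lower the label of the winner to its
new category if necessary, that is, by at most $g$. These changes add $O(g)$ to $\Phi$ and to
the variation of the root list.

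Name the nodes of a pair $v$ and $w$ so that $s(v)\geqslant s(w)$. $\Der$ raises their values to
$1+c(v)-\kappa$ and $1+c(w)-\kappa$, at a total charge of at most $W$ for all pairs. It then
makes one pair step in which the nodes $v$ win. For a degenerate link of this step, either both
nodes are permanent, or $c(w)<\kappa+1\leqslant c(v)+1$. So the corresponding link of the heap is
phantom or has growth at least $\log(3/2)$, and the charge is affordable. We now correct the
forest of $\Der$ pair by pair.
\begin{enumerate}
\item Suppose the link is real and $v$ wins it in the heap. The value of $w$ agrees
  with~\eqref{eq:attach}. The new residual of $v$ is at most its value in $\Der$, which we lower.
\item Suppose the link is real and $w$ wins it in the heap. Then both nodes are temporary, and
  the growth is at least $1$. $\Der$ has produced lists $\hat v\,w\,X$ and $\hat w\,Y$. We lower
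  $w$ to $1$, cut behind $w$ and behind $\hat w$, and form $\hat v\,w\,Y$ and $\hat w\,X$. Then we
  exchange the names of the two items. The loser now has value $1$, as~\eqref{eq:attach}
  requires, and the winner is lowered as in case~1. The charge $O(1)$ is affordable.
\item Suppose the link is phantom and involves a temporary node, so that $v$ is temporary. We
  lower $v$ to $1$. If $w$ is finite, we lower it to $1$ and take it out of the list of
  $\hat v$, and otherwise we erase it. If $w$ wins in the heap, we take $v$ out of the free
  list and put $w$ in its place, creating it anew if it is permanent. Finally a temporary
  winner is raised to its residual. The charge $O(\log\log n)$ is affordable.
\item Suppose both nodes are permanent. Then there is nothing to correct.\qedhere
\end{enumerate}
\end{proof}

\begin{lemma}\label{l:acc}
An accumulation round on a root list of variation $W$ can be followed so that the increase of
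$\Phi$ is affordable, and the charge of $\Der$ is at most $6W$ plus an affordable amount.
\end{lemma}
\begin{proof}
Call the first node of the root list a \emph{record}, and likewise every node that wins against
the tree accumulated before it. The list then reads $p_1B_1p_2B_2\dots$, where the $p_j$ are the
records. The round puts $\overline{B_j}\,p_{j-1}$ in front of the old children of $p_j$. Let
$c_j$ and $\gamma_j$ be the categories of $p_j$ before and after the round. For temporary $p_j$,
the difference $c_j-\gamma_j$ is the total growth of the links won by $p_j$ in the round.

\medskip\noindent\emph{Phantom links.}
We first remove from the root list all permanent records, and all nodes of the blocks $B_j$ that
lose a phantom link. The block of a permanent record disappears entirely. Neither $\Phi$ nor the
variation increases. In $\Der$, permanent nodes are erased, and temporary ones are lowered to $1$
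and taken out at an affordable charge. From now on $B_j$ denotes what remains of the block.

\medskip\noindent\emph{The annotated forest.}
Whenever a record $p_{j-1}$ loses a real link to $p_j$, we attach a copy of it to $p_j$.
By~\eqref{eq:attach} the copy has residual $\max(1,\gamma_{j-1}-c_j)$. Then we treat the
temporary records from right to left. We lower the label of $\hat p_j$ to $\gamma_j+1$, and that
of $p_j$ to at most $\gamma_j+1$. Both changes are at most $c_j-\gamma_j$. We move $B_j$ by
Lemma~\ref{l:transfer} and erase the original $p_j$.

A node $w\in B_j$ now has a label exceeding its category only if $c(w)<\gamma_j+1$. Then $w$
accounts for more than half of the final size of $p_j$. So there is at most one such $w$, and if
there is one, then $c_j-\gamma_j\geqslant1$. We lower its label from $\gamma_j+1$ to $c(w)$,
that is, by at most $1$. The forest is annotated again, and the increase of $\Phi$ is affordable.
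No node of a block ends up with a smaller label than it had, so its residual has not increased.

\medskip\noindent\emph{The derivation.}
Here $\lambda$ and $e$ denote labels and residuals as they were right after the removal of the
phantom links. A \emph{chain} is a maximal sequence of consecutive temporary records in which
each but the last loses a real link to the next. The last record of a chain is the new root or
loses a phantom link. Hence $O(\log\log n)$ per chain is affordable.

For each chain, $\Der$ lowers the first record to $1$ and cuts the free list before it. If this
record wins a real link against a permanent record, a new infinite item is placed behind its head.
Then its value is restored. Each chain, with its blocks, is now a free list, which we renumber
as $p_1B_1\dots p_rB_r$.

Let $\eta_j$ be the largest label in $p_jB_j$, and put
\[
  \delta_j=1+(\gamma_j-\eta_j)^+ .
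\]
Every $x$ in $p_jB_j$ has $c(x)\geqslant\gamma_j$ and $\lambda(x)\leqslant\eta_j$, so
$e(x)\geqslant\delta_j$. Therefore $\Der$ can lower each $p_j$ to $\delta_j$ and fold the list.
This produces the required lists, and gives $p_r$ the required value $1$. The values in the blocks
are then lowered to the new residuals.

For $j<r$ let $\nu_j$ be the difference between the largest and the smallest label in
$p_jB_jp_{j+1}B_{j+1}$. Two neighbours lie together in at most two of these stretches. So, summing
over all chains,
\begin{equation}\label{eq:nu}
  \sum T_2(\nu_j)\leqslant2W .
\end{equation}
Since $p_j$ becomes a real child of $p_{j+1}$, we have $\gamma_{j+1}\leqslant\gamma_j$. Hence
$\delta_{j+1}\leqslant\delta_j+\nu_j$, and
\begin{equation}\label{eq:inc}
  (\log\delta_{j+1}-\log\delta_j)^+\leqslant T_2(\nu_j).
\end{equation}
Moreover $\gamma_j\leqslant\delta_j-1+\eta_j$ and
$\delta_{j+1}\leqslant e(p_{j+1})=1+c_{j+1}-\lambda(p_{j+1})$. Together these give
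\begin{equation}\label{eq:target}
  \gamma_j-c_{j+1}\leqslant\delta_j-\delta_{j+1}+\nu_j .
\end{equation}
The fold leaves $p_j$ with the value $1+(\delta_j-\delta_{j+1})^+$, whereas its residual in $\For$
is $\max(1,\gamma_j-c_{j+1})$. By~\eqref{eq:target} we reach the residual by lowering, or by a
raise of charge at most $T_2(\nu_j)$.

It remains to bound the charge of the fold. The term $1+\log\delta_1$ is $O(\log\log n)$, and the
increments are bounded by~\eqref{eq:inc}. Suppose $j<r$ and $\delta_j<4$. If $\nu_j\geqslant1$,
then $T_2(\nu_j)\geqslant1$ pays for this index. Otherwise $\gamma_j-c_{j+1}<4$
by~\eqref{eq:target}, so the link of $p_j$ with $p_{j+1}$ has growth at least $\log(17/16)$, and
the unit charge is affordable. In all we have used each $T_2(\nu_j)$ at most three times,
and~\eqref{eq:nu} completes the proof.
\end{proof}

\begin{example}[continued from Example~\ref{ex:heap}]
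Consider again the root list with sizes $2^t,\dots,4,2$. Assume that all links are real and that
each label equals the category, so that all residuals are $1$. There is a single record, and its
category falls by less than $1$. The labels in its block are at least $\gamma_1+1$, so
Lemma~\ref{l:transfer} leaves them alone. The list is reversed, the residuals remain $1$, and
$\Phi$ grows by $O(1)$.
\end{example}

We arrive at the main result.

\begin{theorem}\label{t:main}
Consider a sequence of $M$ operations on initially empty pairing heaps in the forward variant,
including $K$ decrease-keys and $D$ deletions, in which no heap has more than $n\geqslant4$ nodes.
The sequence performs $O(\Gamma)$ links and takes time
\[
  O(M+K\log\log n+D\log n).
\]
\end{theorem}
\begin{proof}
Let $N$ be the number of links in all pairing rounds. It equals the cost of $\Der$. Let $S$ be the
sum of the variations of the root lists at the start of the pairing rounds. A root list with fewer
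than two nodes has variation $0$ and is unchanged by its pairing round.

By Lemmas~\ref{l:outer}, \ref{l:pairing} and~\ref{l:acc}, the charge of $\Der$ is at most
$7S+O(\Gamma)$, and the increases of $\Phi$ add up to $O(\Gamma)$. As $\Phi$ starts at $0$ and is
never negative, the decreases $\Delta$ of Lemma~\ref{l:pairing} also add up to $O(\Gamma)$. A pairing
round on $k\geqslant2$ nodes makes at least $k/3$ links, so
\[
  S\leqslant O(\Gamma)+216\eps N .
\]
Let $A$ be the constant that Theorem~\ref{t:sound} provides for $T_2$. It does not depend on the
present $\eps$, and we choose $\eps=1/(3024A)$. Then
\[
  N\leqslant A\,(7S+O(\Gamma))\leqslant O(\Gamma)+N/2 ,
\]
and so $N=O(\Gamma)$. An accumulation round makes no more links than the preceding pairing round,
and there are at most $I+K$ outer links. Finally, each operation takes constant time plus constant
time per link.
\end{proof}

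The bounds cannot be improved. Insertions followed by deletions sort the keys, so a deletion needs
$\Omega(\log n)$ amortised comparisons when insertion takes constant time. Given logarithmic
insertion and deletion, Fredman's bound~\cite{Fredman} requires $\Omega(\log\log n)$ amortised time
for decrease-key. That it applies to the forward variant is noted in~\cite{DKKZ}.

\section{Conclusion}\label{s:concl}

We have shown that the forward variant of pairing heaps attains the known lower bounds for all
operations at once. The reversal of siblings, which defeats the classical potential, turns out to be
harmless once a subtree is measured relative to an inherited annotation rather than to its current
position. If the three layers of the proof are unfolded, each real child carries a vector of three
labels. These exist only in the analysis, and the data structure stores nothing beyond keys and
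pointers.

We have made no attempt to keep the constants small, and our $n$ is the largest size of a heap rather
than its current size. Two further questions remain. Dorfman et al.~\cite{DKKZ} ask what happens if
the pairing round is followed by arbitrary links between neighbours. A winner may then interleave two
blocks, which Lemma~\ref{l:transfer} does not cover. Secondly, our annotations are chosen with
knowledge of the whole sequence of operations. It would be interesting to know whether a type system
for logarithmic amortised cost, such as that of~\cite{HLMOZ}, can be extended to express them.

\end{document}
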